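\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ti}{\widetilde}
\newcommand{\ls}{\lesssim}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Wave maps on a background with trapping]{The Cauchy problem for wave maps on a curved background with trapping}
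\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps $u:\R\times M\to N$, where $M$ is an asymptotically Euclidean manifold of any dimension $d\ge3$. The metric need not be close to the flat one and may have trapped geodesics. Under two conditions on the trapping, both satisfied by every normally hyperbolic trapped set, we prove global existence and regularity for data that are small in the critical norm $\dot H^{d/2}\times\dot H^{d/2-1}$. No derivatives are lost, although local energy decay does lose derivatives on such manifolds. For $d\ge4$ and arbitrary trapping, we show that the small data theory with a global $L^2_tL^{2d}_x$ bound holds exactly when linear waves obey that bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave Maps}
Let $(M,g)$ be a Riemannian manifold of dimension $d$, and give $\R\times M$ the metric $-dt^2+g$. Let $N\subset\R^{n_0}$ be a submanifold with second fundamental form $S$. A map $u:\R\times M\to N$ is a wave map if $\Box u=(-\p_t^2+\Delta_g)u$ is normal to $N$. Equivalently,
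\begin{equation}\label{wm}
\Box u=S(u)(\p^\alpha u,\p_\alpha u).
\end{equation}
We prescribe $u[0]=(u,\p_tu)|_{t=0}=(u_0,u_1):M\to TN$. The norm left invariant by the Euclidean scaling is that of $\dot H^{d/2}\times\dot H^{d/2-1}$.

\subsection{History and Overview}
For $M=\R^d$, small data in the critical Sobolev space were treated by Tao \cite{Tao1,Tao2}, following Tataru's work in Besov spaces \cite{Tat1}. Other targets were handled in \cite{KR,Kri,SS,Tat2}, among other papers.

Lawrie \cite{Law} adapted the method of Shatah and Struwe \cite{SS} to small perturbations of the Euclidean metric on $\R^4$, using the Strichartz estimates of Metcalfe and Tataru \cite{MT}. Lawrie, Oh and Shahshahani \cite{LOS} treated hyperbolic space for $d\ge4$. D'Ancona and Zhang \cite{DZ} treated equivariant maps on a class of rotationally symmetric manifolds. For local results above the critical regularity we refer to Gavrus, Jao and Tataru \cite{GJT} and the references there. We know of no global result at the critical regularity, without symmetry, that allows a trapped geodesic.

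Trapping forces a loss of at least a logarithm of the frequency in the resolvent estimates behind local energy decay \cite{BBR}. A critical problem has no regularity to spare for this. For the linear Schr\"odinger equation, Burq, Guillarmou and Hassell \cite{BGH} showed that Strichartz estimates can survive the loss; see also \cite{BM}. The method of \cite{SS,Law}, however, needs an estimate that is $L^2$ in time. When $d=3$ this fails even on flat space.

We do not treat the connection perturbatively. Its low frequencies stay in the linear operator as a skew-adjoint potential. For this operator we prove the $L^2_tL^\infty_x$ estimate on any set of times of total length $L$ periods, losing a power of $\log L$ \emph{that is independent of the frequency}. Next we show that each nonlinear interaction is negligible outside a set of times whose size is polynomial in the ratios of the frequencies involved. These two facts do not yet close, because the loss feeds back into the potential. The last ingredient is a null form estimate that loses a strictly smaller power of $\log L$.

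Several tools are borrowed. Frequency envelopes, and a frame built one frequency at a time, come from \cite{Tao1,Tat2}. The div-curl system is that of \cite{KR,SS,Kri}. The use of energy flux through null hypersurfaces in bilinear estimates goes back to \cite{Tat1,Tao3}, and \eqref{B} below is a weak variable coefficient form of Wolff's theorem \cite{Wol}. The interaction functional in Lemma \ref{glimm} is in the tradition of \cite{Gli,PV,WZ}. The absence of loss away from the trapped set is a known principle, see \cite{DV}. Rescaled microlocal analysis at low frequency appears in \cite{BR,BM}.

\subsection{Notation}
We write $a\ls b$ for $a\le Cb$. The constants $C,c>0$ may change between occurrences. The symbol $\nabla$ is the covariant derivative on $M$, $du=(\p_tu,\nabla u)$, and $\|\cdot\|_p$ is the norm of $L^p(M)$. Set
\[
\La=\sqrt{-\Delta_g},\qquad s=\tfrac d2-1,\qquad k_+=\max(k,0).
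\]
Let $P_k=\varphi(2^{-k}\La)$, $k\in\mathbb Z$, be a dyadic partition of unity with $\varphi$ supported in $[\frac12,2]$. Put $\ti P_k=P_{k-1}+P_k+P_{k+1}$.

\subsection{Geometric Framework}
Throughout, $M$ is smooth, complete, connected and without boundary, and $d\ge3$. Outside a compact set, $M$ is diffeomorphic to the exterior of a ball in $\R^d$, and there
\begin{equation}\label{AE}
|\p^\alpha(g_{ij}-\delta_{ij})|\le C_\alpha|x|^{-\rho-|\alpha|}\quad\text{for some }\rho>0\text{ and all }\alpha.
\end{equation}
We fix a smooth function $\ang x\ge1$ equal to $|x|$ near infinity. Our conditions on the trapping are the following. They are required for every compact $K\subset M$, with constants $C,c$ depending on $K$.
\begin{itemize}
\item[(H1)] For all $x\in M$ and $T\ge0$, the set of unit vectors $\omega\in T_xM$ such that $\exp_x(t\omega)\in K$ for all $|t|\le T$ has measure at most $Ce^{-cT}$.
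\item[(H2)] For some $\gamma\ge0$ independent of $K$, all smooth $v$ supported in $K$ and all $\tau\ge C$,
\[
\|v\|_2\le C\tau^{-1}(\log\tau)^\gamma\|(\Delta_g+\tau^2)v\|_2.
\]
\end{itemize}
One conclusion uses a stronger form of (H1).
\begin{itemize}
\item[(H1$'$)] Near each point there is a nowhere vanishing vector field $Y$ such that the vectors in (H1) satisfy $|g(\omega,Y)|\le Ce^{-cT}$.
\end{itemize}
In Section \ref{examples} we check (H1) and (H2) for nontrapping metrics, for all normally hyperbolic trapped sets, and for thin hyperbolic ones. Condition (H1$'$) holds for nontrapping metrics and for nondegenerate unstable photon spheres.

The target $N$ is complete and has a tubular neighborhood of fixed width, on which the nearest point projection $\pi$ has bounded derivatives of every positive order. Every compact manifold qualifies. We fix $u_\infty\in N$. We write $u[t]\in\mathcal H^\sigma$ if $(u(t)-u_\infty,\p_tu(t))\in H^\sigma\times H^{\sigma-1}$. The critical norm is
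\[
\|u[t]\|_*=\|\La^{d/2}(u(t)-u_\infty)\|_2+\|\La^{d/2-1}\p_tu(t)\|_2.
\]

\subsection{Main Results}

\begin{thm}\label{main}
Let $d\ge3$ and assume \eqref{AE}, {\rm(H1)} and {\rm(H2)}. There is $\ep_0>0$ such that the following holds whenever $u[0]\in\mathcal H^{d/2}$ and $\|u[0]\|_*\le\ep_0$.
\begin{enumerate}
\item[(i)] There is a global wave map with these data, continuous in $\mathcal H^{d/2}$. For each $p>2$ it satisfies
\[
\sup_t\|u[t]\|_*+\Big(\sum_k2^{2k(\frac1p-1)}\|dP_ku\|_{L^p_tL^\infty_x}^2\Big)^{1/2}\ls_p\|u[0]\|_*.
\]
If $u[0]\in\mathcal H^\sigma$ with $\frac d2<\sigma\le\infty$, then $u[t]\in\mathcal H^\sigma$ for all $t$. In particular the classical solution with data in $\mathcal H^\infty$ is global.
\item[(ii)] If $d\ge4$, then $\|du\|_{L^2([t,t+1];L^{2d})}\ls\|u[0]\|_*$ for all $t$. The solution is unique among those with $du\in L^2_{\rm loc}(\R;L^{2d})$.
\item[(iii)] If $d\ge4$ and {\rm(H1$'$)} holds, then $\|du\|_{L^2(\R;L^{2d})}\ls\|u[0]\|_*$.
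\end{enumerate}
\end{thm}

For $d=4$, the conclusions (i)--(iii) include those of \cite{Law}. Without any condition on the geodesics, we can say exactly when the conclusions of \cite{Law} hold.

\begin{thm}\label{iff}
Let $d\ge4$ and assume only \eqref{AE}. The following are equivalent.
\begin{enumerate}
\item[(a)] Solutions of $\Box\phi=0$ satisfy $\|d\phi\|_{L^2(\R;L^{2d})}\ls\|\phi[0]\|_*$.
\item[(b)] For every target $N$, all data in $\mathcal H^{d/2}$ with $\|u[0]\|_*$ small have a global solution, continuous in $\mathcal H^{d/2}$, with
\[
\sup_t\|u[t]\|_*+\|du\|_{L^2(\R;L^{2d})}\ls\|u[0]\|_*.
\]
\end{enumerate}
\end{thm}

Some condition on the trapping is needed for this.

\begin{prop}\label{counter}
There are smooth metrics on $\R^4$, Euclidean outside a compact set, with $\|g-\delta\|_{L^\infty}+\|\p g\|_{L^{4,1}}+\|\p^2g\|_{L^{2,1}}$ arbitrarily small, that admit smooth wave maps $u^k$ into $S^1$ with $\|u^k[0]\|_*\to0$ and $\|du^k\|_{L^2_tL^8_x}\to\infty$.
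\end{prop}

\begin{rem}
Thus the Lorentz norm bounds in \cite{Law} do not imply the weighted smallness condition of \cite{MT}. The proof in \cite{Law} uses that condition, and it should be read as a hypothesis there. It permits slower decay than a power, so it is not contained in \eqref{AE}.
\end{rem}

\begin{rem}
For $d=3$ we claim uniqueness only for classical solutions. We do not treat $d=2$, and we do not know whether (H1) can be dropped when (H2) holds.
\end{rem}

\section{Uniqueness}\label{uniq}

The argument of \cite{SS} applies. Let $d\ge4$. Let $u,v$ be solutions with the same data, continuous in $\mathcal H^{d/2}$, with $du,dv\in L^2_{\rm loc}L^{2d}$, and put $w=u-v$. Since $\Box u\perp\p_tu$ and $\Box v\perp\p_tv$, subtracting the equations gives
\[
|\ang{\Box w,\p_tw}|\ls(|du|^2+|dv|^2)|w||dw|.
\]
Indeed, the term with $S(u)-S(v)$ contains a factor $w$. The remaining term is normal at $v$, and the component of $\p_tw$ normal at $v$ is $O(|w||du|)$. The Sobolev inequality $\|w\|_{2d/(d-2)}\ls\|\nabla w\|_2$ now gives
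\[
\tfrac d{dt}\|dw\|_2^2\ls(\|du\|_{2d}^2+\|dv\|_{2d}^2)\|dw\|_2^2,
\]
so $w=0$ by Gronwall's inequality.

\section{Moving Frame \& Connection Form Estimates}

\subsection{Littlewood--Paley Theory}
The operator $\cR=\nabla\La^{-1}$ is an isometry on $L^2$. For a real space-time $1$-form $F=(F_0,F_x)$ and a complex function $z$, set
\[
JF=F_0-i\cR^*F_x,\qquad\cE^+z=(z,i\cR z),\qquad\cE z=\re\cE^+z,\qquad\cP_k=\cE P_kJ,
\]
and define $\ti\cP_k$ likewise. Then $\cE$ is an isometry, $J$ is its real adjoint, and $\cP_kd\phi=dP_k\phi$. Put $\ell_k(x)=(2^k+\ang x^{-1})^{-1}$. The next lemma is proved in Section \ref{kernelproof}.

\begin{lem}\label{kernel}
Let $\psi$ be an even Schwartz function. Let $\sigma_0=1$, and $\sigma_a=2^k\ell_k^{1-a}$ for $a\ge1$. For all $a,b,n$, the kernel of $\psi(2^{-k}\La)$ satisfies
\[
|\nabla_x^a\nabla_y^bK(x,y)|\ls2^{kd}\sigma_a(x)\sigma_b(y)(1+2^k\dist(x,y))^{-n}.
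\]
Moreover $\|d\phi\|_p^2\ls\sum_k\|dP_k\phi\|_p^2$ for $2\le p<\infty$.
\end{lem}

So Bernstein's inequalities hold. Also, commutators of $P_k$, $\cR P_k$ or $\cP_k$ with a function $f$ have norm $O(2^{-k}\|\nabla f\|_\infty)$ on every $L^p$. In place of exact frequency localization of products we use the norms
\[
\|F\|_{k,p}=\sum_{a\le2d}\|\ell_k^a\nabla^aF\|_p,\qquad\tn F_k=2^{ks}\|F\|_{k,2}+2^{-k}\|F\|_{k,\infty}.
\]
Note that $\tn{FG}_k\ls\|F\|_{j,\infty}\tn G_k$ for $j\le k$.

\begin{lem}\label{reg}
We have $2^{ls}\|P_lJF\|_2\ls w_{lk}\tn F_k$, where $w_{lk}=2^{(l-k)s}$ for $l\le k$ and $w_{lk}=2^{k-l-2(l_+-k_+)}$ for $l\ge k$.
\end{lem}

\begin{proof}
Only $l>k$ needs proof. Let $\tn F_k=1$ and $\chi=\chi_0(2^l\ang x)$, where $\chi_0$ is supported in $[0,1)$ and equals one near $0$. Then $\chi=0$ if $l\ge0$, and otherwise $2^{ls}\|\chi F\|_2\ls2^{k-l}$. Since $\cR^*\nabla\dv=-\La^2\cR^*$, the remainder contributes at most
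\[
2^{l(s-2d)}\|\nabla^{2d}((1-\chi)F)\|_2\ls2^{(k-l)(2d-s)}+2^{k-l}2^{-3dl_+/2}.
\]
Here we used $\ell_k^{-2d}\ls2^{2dk}+\ang x^{-2d}$, with the $L^2$ bound on $F$ for the first term and the $L^\infty$ bound for the second.
\end{proof}

An \emph{envelope} is a positive sequence with $c_k\le2^{|k-l|/8+2(l_+-k_+)_+}c_l$ for all $k,l$. Since $s\ge\frac12$, envelopes satisfy
\begin{equation}\label{env}
w_{lk}c_k\le2^{-3|k-l|/8}c_l.
\end{equation}

\subsection{Connection Form Estimates}
Until Section \ref{exist}, $u$ is a nonconstant solution in $\mathcal H^\infty$ on a compact time interval. Set $u_k=P_k(u-u_\infty)$ and $U_k=u_\infty+\sum_{j\le k}u_j$. Extend $U_\sigma$ to real $\sigma$ by linear interpolation. At each time put
\[
a_k=2^{ks}\|du_k\|_2,\qquad b_k=2^{-k}\|du_k\|_\infty,\qquad\beta_l=\sup_k\varpi_{lk}b_k,
\]
where $\varpi_{lk}=\min(2^{3(k-l)/4},2^{(l-k)/4})$. Then $b_k\ls a_k$ and $\varpi_{lk}\beta_k\le\beta_l$. We assume
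\begin{equation}\label{small}
\sup_ka_k\le\ep\ll1.
\end{equation}

Then $\|\nabla U_k\|_\infty\ls\ep2^k$ and $\|u-U_k\|_2\ls\ep2^{-kd/2}$. Averaging over a ball of radius $2^{-k}$ gives $\dist(U_\sigma,N)\ls\ep$. Let $\Pi_\sigma=\Pi(U_\sigma)$ be the orthogonal projection onto $T_{\pi(U_\sigma)}N$. Define orthogonal matrices by
\[
\p_\sigma O_\sigma=[\p_\sigma\Pi_\sigma,\Pi_\sigma]O_\sigma,\qquad O_{-\infty}=I.
\]
The limits $\sigma\to\pm\infty$ cause no difficulty, since $u-u_\infty\in H^\infty$. We have $\Pi_\sigma O_\sigma=O_\sigma\Pi_{-\infty}$. Put
\[
e_\sigma=O_\sigma\Pi_{-\infty},\qquad q=O_\infty^Tdu=e_\infty^Tdu,\qquad A=e_\infty^Tde_\infty,
\]
and
\[
z_k=P_kJq,\qquad q_k=\cE z_k,\qquad\ti q_k=O_k^TdU_k-O_{k-1}^TdU_{k-1}.
\]
Thus $q=O_j^TdU_j+\sum_{k>j}\ti q_k$ for every $j$.

\begin{prop}\label{frame}
Assume \eqref{small}.
\begin{enumerate}
\item[(i)] We have $\tn{\ti q_k}_k\ls a_k$ and $\|O_k^TdU_k\|_{k,\infty}\ls2^k\beta_k$.
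\item[(ii)] We have $A=\sum_{i\le j}A^{ij}$. Here $A^{ij}=\Gamma^{ij}(u_j,du_i)$, where $\Gamma^{ij}(t,x)$ is a bounded bilinear map with values in skew matrices, and
\[
\|A^{ij}\|_{j,\infty}\ls\kappa_{ij}:=2^i\beta_i\beta_j,\qquad\tn{A^{ij}}_j\ls2^{i-j}\beta_ia_j.
\]
\item[(iii)] If $\mathsf r_l$ is either $q_l-O_l^Tdu_l$ or $q_l-\ti q_l$, then
\[
2^{ls}\|\mathsf r_l\|_2+2^{-l}\|\mathsf r_l\|_\infty\ls\sum_kw_{lk}\beta_ka_k,\qquad2^{-l}\|\mathsf r_l\|_\infty\ls\ep^{7/8}\beta_l^{9/8}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{kernel}, $2^j\|u_j\|_{j,p}+\|du_j\|_{j,p}\ls\|du_j\|_p$, and $|\nabla^au_j|\ls2^j\ell_j^{1-a}b_j$ for $a\ge1$. Differentiate the equation for $O_\sigma$. Its propagator is orthogonal, so induction on $a$ gives
\[
|\nabla^aU_\sigma|+|\nabla^aO_\sigma|\ls2^k\ell_k^{1-a}\beta_k\qquad(\sigma\le k,\ a\ge1).
\]
It also gives $\|O_k-O_{k-1}\|_{k,p}\ls2^{-k}\|du_k\|_p$. Since $\ti q_k=O_k^Tdu_k+(O_k-O_{k-1})^TdU_{k-1}$, part (i) follows.

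We have $\p_\sigma e=(\p_\sigma\Pi)e$, $e^T\p_\sigma e=0$ and $(1-\Pi)de=(d\Pi)e$. Hence
\[
\p_\sigma(e^Tde)=e^T[\p_\sigma\Pi,d\Pi]e.
\]
For $j-1<\sigma<j$ we have $\p_\sigma U=u_j$, while $dU$ is a combination of the $du_i$ with $i\le j$. Integration in $\sigma$ gives (ii).

For (iii), let $G_k=\ti q_k-\ti\cP_k(O_k^Tdu_k)$. It is the sum of $[O_k^T,\ti\cP_k]du_k$ and $(O_k-O_{k-1})^TdU_{k-1}$. Lemma \ref{kernel} gives $\tn{G_k}_k\ls\beta_ka_k$ and $\|G_k\|_\infty\ls2^k\beta_k^2$. Now
\[
q_l=\sum_{|k-l|\le2}\cP_l\ti\cP_k(O_k^Tdu_k)+\sum_k\cP_lG_k.
\]
The first sum and $\ti q_l$ both differ from $O_l^Tdu_l$ by $O(\sum_{|k-l|\le2}\beta_k\|du_k\|_p)$ in $L^p$. Lemma \ref{reg} and Bernstein's inequality give the first bound in (iii). They also give
\[
2^{-l}\|\cP_lG_k\|_\infty\ls\min(2^{k-l}\beta_k^2,\ep w_{lk}\beta_k).
\]
Take the geometric mean with weights $\frac18,\frac78$ and use $\beta_k\le\varpi_{lk}^{-1}\beta_l$. The result is at most $2^{-|k-l|/32}\ep^{7/8}\beta_l^{9/8}$, which proves the second bound.
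\end{proof}

The errors in (iii) can be absorbed. For any envelope, the bounds $a_k\ls c_k$ and $2^{ks}\|z_k\|_2\ls c_k$ are therefore equivalent. When they hold,
\begin{equation}\label{equiv}
2^{ls}\|\mathsf r_l\|_2+2^{-l}\|\mathsf r_l\|_\infty\ls\beta_lc_l,\qquad\beta_l\ls\sup_k\varpi_{lk}2^{-k}\|q_k\|_\infty.
\end{equation}
The absorption is legitimate because $\sup_ka_k/c_k<\infty$ for maps in $\mathcal H^\infty$.

\section{Wave Equation for $du$}

Define the null form
\[
Q(\xi,\zeta)=(-\xi_0\zeta_0+\xi_x\cdot\zeta_x,\ \xi_x\zeta_0-\xi_0\zeta_x).
\]
If $\xi$ is matrix valued, it acts on $\zeta$. If both are vector valued, $Q$ is taken on all pairs of components. Equation \eqref{wm} and $d(du)=0$ give
\[
\p_tq=(\dv q_x,\nabla q_0)+Q(A,q).
\]
Applying $P_lJ$, we obtain
\begin{equation}\label{eq}
(\p_t+i\La)z_l=\sum_{i\le j}F^{ij}_l,\qquad F_l^{ij}=P_lJQ(A^{ij},q).
\end{equation}
Suppose $a_k\ls c_k$ for an envelope. Proposition \ref{frame}, Lemma \ref{reg} and \eqref{env} yield
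\begin{equation}\label{crude}
\begin{aligned}
2^{ls}\|P_lJQ(A^{ij},O_j^TdU_j)\|_2&\ls\kappa_{ij}2^{-3|j-l|/8}c_l,\\
2^{ls}\|P_lJQ(A^{ij},\ti q_k)\|_2&\ls\kappa_{ij}2^{-3|k-l|/8}c_l\qquad(k>j).
\end{aligned}
\end{equation}

For a $1$-form $A$ with values in real skew matrices, define the skew-adjoint operator
\[
V_l[A]=-A_0+\tfrac i2\big(A_x\cdot\cR\ti P_l-\ti P_l\cR^*A_x\big).
\]
It is the leading part of the action of a low frequency connection.

\begin{lem}\label{para}
We have
\[
\|P_lJQ(A,\cE P_kz)-V_l[A]P_lP_kz\|_2\ls2^{C|k-l|}2^{-l}\|\nabla A\|_\infty\|P_kz\|_2.
\]
\end{lem}

\begin{proof}
For a vector field $Y$, integration by parts gives
\[
|\ang{[\Delta_g,Y]f,h}|\ls\|\nabla Y\|_\infty(\|\nabla f\|_2\|\nabla h\|_2+\|\Delta_gf\|_2\|h\|_2).
\]
By the Helffer--Sj\"ostrand formula, $\|[\psi(2^{-k}\La),Y]\|\ls\|\nabla Y\|_\infty$ for $\psi\in C_c^\infty(0,\infty)$. Take $Y=A_x\cdot\nabla$, so that $A_x\cdot\cR=Y\La^{-1}$ and $-\cR^*A_x=\La^{-1}(Y+\dv A_x)$. If $P_kz=f-ih$ with $f,h$ real, then
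\[
JQ(A,\cE P_kz)=-A_0f+Y\La^{-1}h-i\cR^*A_xf+i\cR^*A_0\cR h.
\]
Apply $P_l$, move $A_0$ and $Y$ to the left, and use $\cR^*\cR=1$. Up to the stated error we get $(-A_0+iY\La^{-1})P_lP_kz$. The same is true of $V_l[A]P_lP_kz$.
\end{proof}

\section{A Priori Estimates}

\subsection{The Linear Estimates}
Let $I$ be a compact interval, $\la=2^l$ and $\nu\ge1$. A skew matrix valued $1$-form $A$ on $I\times M$, measurable in $t$, is \emph{$\delta$-slow} at frequency $\la$ if
\[
\|A\|_{L^\infty_{t,x}}+\big\||\nabla A|+\ang x^{-1}|A|\big\|_{L^1_tL^\infty_x}\le\delta\la.
\]
Let $X^\nu_\la(I)$ be the set of $z\in C(I;L^2)$ with the following properties. The $\La$-spectrum of $z$ lies in $[\la/2,2\la]$, we have $\la^s\|z\|_{L^\infty L^2}\le1$, and for every integer $m\ge1$ there is a decomposition
\begin{equation}\label{X}
(\p_t+i\La)z=V_l[A^m]z+f^m,\quad A^m\text{ is $2^{-m}$-slow},\quad\la^s\|f^m\|_{L^1L^2}\le m^\nu.
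\end{equation}

\begin{thm}\label{linear}
Assume {\rm(H1)} and {\rm(H2)}. There are $\alpha\in(0,1)$, $p_0\in[\frac95,2)$ and $C$, depending only on $M$, such that the following holds for every $\nu\ge1$, with $\nu'=\nu+2\gamma+2$. Let $z\in X^\nu_\la(I)$ and $z'\in X^\nu_{\la'}(I)$, where $\la\le\la'$. Let $L\ge2$, and let $E\subset I$ have measure at most $L/\la$. Then
\begin{align}
\|\cE^+z\|^2_{L^2(E;L^\infty)}&\ls_\nu\la(\log L)^{\nu'},\label{S}\\
(\la')^s\|Q(\cE z,\cE z')\|_{L^{p_0}(I;L^2)}&\ls_\nu\la^{1-1/p_0}(\la'/\la)^C,\label{B}\\
(\la')^{2s}\|Q(\cE z,\cE z')\|^2_{L^2(E;L^2)}&\ls_\nu\la(\log L)^{\alpha\nu'}.\label{G}
\end{align}
\end{thm}

The proof occupies Section \ref{lin}. Applying \eqref{S} to the level sets of the bounded function $t\mapsto\|\cE^+z(t)\|_\infty$ gives
\begin{equation}\label{Sp}
\|\cE^+z\|_{L^pL^\infty}\ls_{\nu,p}\la^{1-1/p}\qquad(p>2).
\end{equation}

\subsection{The Bootstrap}
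Since $\alpha<1$, we may fix $\nu$ so large that
\begin{equation}\label{nu}
2+\tfrac12(1+\alpha)\nu'\le\nu.
\end{equation}

\begin{prop}\label{boot}
Assume {\rm(H1)}, {\rm(H2)}, and \eqref{small} on $I$. Let $c_k\le\ep$ be an envelope with $z_k/c_k\in X^\nu_{2^k}(I)$ for all $k$. Then for all $l$ and $m\ge1$ the right side of \eqref{eq} equals $V_l[A^m]z_l+f^m$, where $A^m$ is $C\ep^22^{-m}$-slow and
\[
2^{ls}\|f^m\|_{L^1L^2}\le C\ep^2m^\nu c_l.
\]
\end{prop}

\begin{proof}
Fix $l$. For $i\le j$ put $n=1+|i-l|+|j-l|$. By \eqref{equiv} and \eqref{Sp}, $\|\beta_k\|_{L^p_t}\ls\ep2^{-k/p}$ for $p>2$.

\emph{Step 1: a bound with time exponent below one.} We claim that for some fixed $p_2<1$,
\begin{equation}\label{below}
2^{ls}\|F_l^{ij}\|_{L^{p_2}L^2}\ls2^{Cn}2^{l(1-1/p_2)}\ep^2c_l.
\end{equation}
Since $q=O_\infty^T\sum_kdu_k$, we have $2^{ls}\|F^{ij}_l\|_2\ls\sum_kh_k$, where
\[
h_k=2^{ls}\big\||u_j||Q(du_i,du_k)|\big\|_2.
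\]
Put $du_k$ in $L^2$ if $k\ge l$, and $u_j$ in $L^2$ if $k<l$. Put the other two factors in $L^\infty$. For each $p>2$ this gives
\begin{equation}\label{h1}
\|h_k\|_{L^{p/2}_t}\ls_p2^{Cn-3|k-l|/8}2^{l(1-2/p)}\ep^2c_l,
\end{equation}
with $C$ independent of $p$. On the other hand, by Proposition \ref{frame}(iii) and \eqref{equiv},
\begin{multline}\label{swap}
2^{ks}\big(\|Q(du_i,du_k)\|_2+\|Q(du_i,q_k)\|_2\big)\\
\ls2^{ks}\|Q(q_i,q_k)\|_2+2^ic_k(\ep^{7/8}\beta_i^{9/8}+\beta_i\beta_k).
\end{multline}
The right side is controlled in $L^{p_0}_t$, by \eqref{B} and because $\frac98p_0>2$. Choose $p_3>2$ with $1/p_1:=1/p_0+1/p_3>1$, and put $\beta_j$ in $L^{p_3}_t$. Then
\begin{equation}\label{h2}
\|h_k\|_{L^{p_1}_t}\ls2^{Cn+C|k-l|}2^{l(1-1/p_1)}\ep^2c_l.
\end{equation}
Interpolate by H\"older's inequality, giving \eqref{h2} a fixed weight so small that exponential decay in $|k-l|$ remains. Then take $p$ so close to $2$ that the resulting exponent $p_2$ is less than one. Summation in $k$ proves \eqref{below}.

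\emph{Step 2: restriction to few times.} Let $E_{ij}$ be the set of times at which $2^{ls}\|F_l^{ij}\|_2>2^{l-C_1n}\ep^2c_l$. If $C_1$ is large, \eqref{below} gives
\[
2^{ls}\|F_l^{ij}\|_{L^1(I\setminus E_{ij};L^2)}\ls2^{-n}\ep^2c_l,\qquad2^l|E_{ij}|\ls2^{Cn}.
\]
By \eqref{S} and \eqref{equiv},
\begin{equation}\label{onE}
\|\beta_k\|^2_{L^2(E_{ij})}\ls\ep^22^{-k}n^{\nu'}\ \ (k=i,j),\qquad\int_{E_{ij}}\kappa_{ij}\,dt\ls\ep^22^{(i-j)/2}n^{\nu'}.
\end{equation}
Call a term \emph{negligible} if its norm in $L^1(E_{ij};L^2)$ is $O(2^{-cn}2^{-ls}\ep^2c_l)$. Negligible terms can be summed over $i\le j$ and placed in $f^m$. By \eqref{crude} and \eqref{onE}, $F_l^{ij}$ is negligible if $j>l-10$.

\emph{Step 3: low frequency connections.} Let $j\le l-10$, and put $n'=1+c_1(l-j)$ with $c_1$ small. Let
\[
\ti A^{ij}=\big(1-\chi_0(2^{l-(l-j)/(2d)}\ang x)\big)A^{ij},
\]
with $\chi_0$ as in Lemma \ref{reg}. Then
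\begin{equation}\label{slow}
|\ti A^{ij}|\ls\ep^22^i,\qquad|\nabla\ti A^{ij}|+\ang x^{-1}|\ti A^{ij}|\ls2^l2^{(j-l)/(2d)}\kappa_{ij}.
\end{equation}
By \eqref{crude} and \eqref{onE}, replacing $q$ in $F_l^{ij}$ by $\sum_{|k-l|\le n'}\ti q_k$ causes a negligible error. Next replace $\ti q_k$ by $q_k$, and $A^{ij}$ by $\ti A^{ij}$. We use \eqref{equiv} for the first change, and the volume of the support of $\chi_0$ for the second. The error, measured in $2^{ls}\|\cdot\|_2$, is at most
\[
C2^{Cn'}\kappa_{ij}\sum_{|k-l|\le n'}\big(\beta_kc_l+2^{(l-j)/4}2^{-k}\|q_k\|_\infty\big).
\]
We have $\|\kappa_{ij}\|_{L^{3/2}_t}\ls\ep^22^{2(i-j)/3}2^{j/3}$. With \eqref{Sp} for $p=3$, the time integral is
\[
O\big(\ep^2c_l2^{Cn'}2^{2(i-j)/3}2^{(j-l)/12}\big),
\]
which is negligible when $c_1$ is small. Finally, by Lemma \ref{para}, \eqref{onE} and \eqref{slow}, the differences $P_lJQ(\ti A^{ij},q_k)-V_l[\ti A^{ij}]P_lz_k$ with $|k-l|\le n'$ are negligible, even after summing their norms. As $P_lz_k=0$ for $|k-l|>1$, both
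\begin{equation}\label{two}
F_l^{ij}-V_l[\ti A^{ij}]z_l\quad\text{and}\quad F_l^{ij}-\sum_{|k-l|\le1}P_lJQ(\ti A^{ij},q_k)
\end{equation}
are negligible.

\emph{Step 4: conclusion.} Let $A^m=\sum1_{E_{ij}}(t)\ti A^{ij}$, summed over $i\le j\le l-10$ with $n>C_2m$. By \eqref{onE} and \eqref{slow}, $A^m$ is $C\ep^22^{-m}$-slow if $C_2$ is large. For these pairs we use the first expression in \eqref{two}.

There are $O(m^2)$ other pairs with $j\le l-10$, and for them we use the second expression. By \eqref{swap}, \eqref{onE} and \eqref{G}, each contributes at most
\[
C\|\beta_j\|_{L^2(E_{ij})}\sum_{|k-l|\le1}2^{ks}\|Q(du_i,q_k)\|_{L^2(E_{ij};L^2)}\ls\ep^2c_l\,m^{(1+\alpha)\nu'/2}.
\]
The proposition follows from \eqref{nu}.
\end{proof}

\begin{prop}\label{apriori}
Let $c_k$ be an envelope with $a_k(0)\le c_k$ and $\|c\|_{\ell^2}$ small. Let $I\ni0$ be a compact interval of existence.
\begin{enumerate}
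\item[(i)] Under {\rm(H1)} and {\rm(H2)}, we have $a_k(t)\ls c_k$ on $I$, and $\|du_k\|_{L^p(I;L^\infty)}\ls_p2^{k(1-1/p)}c_k$ for $p>2$.
\item[(ii)] Suppose instead that free waves satisfy $\|d\phi\|_{L^2(I;L^{2d})}\le C_S\|\phi[0]\|_*$. Then $a_k(t)\ls c_k$ on $I$ and $\|du\|_{L^2(I;L^{2d})}\ls\|c\|_{\ell^2}$.
\end{enumerate}
The constants and the required smallness depend only on $M,N$ and, in {\rm(ii)}, on $C_S$.
\end{prop}

\begin{proof}
Multiply $c_k$ by a large constant, so that $2^{ks}\|z_k(0)\|_2\ll c_k$. Fix a small $\ep$ and assume $\|c\|_{\ell^2}\ll\ep$. It suffices to consider $t\ge0$.

(i) Suppose the hypotheses of Proposition \ref{boot} hold on $[0,T]$. Since $V_l$ is skew-adjoint, the case $m=1$ gives $2^{ks}\|z_k\|_{L^\infty L^2}\le c_k/2$. Hence $a_k\ls c_k\ll\ep$. So all the hypotheses hold with their constants halved.

By \eqref{crude} and the smoothness of $u$, the right side of \eqref{eq} is $O_{u,I}(2^{-ls}c_l)$ in $L^2$ as long as \eqref{small} holds. Placing it in $f^m$, we extend the hypotheses to $[0,T+\tau]\cap I$, with $\tau>0$ independent of $T$. They hold for $T=0$, and hence on all of $I\cap[0,\infty)$. The space-time bound follows from \eqref{Sp} and \eqref{equiv}.

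(ii) Now we bootstrap $2^{ks}\|z_k\|_{L^\infty L^2}+\|q_k\|_{L^2L^{2d}}\le c_k$. Bernstein's inequality and \eqref{equiv} give $\sum_k2^k\|\beta_k\|_{L^2_t}^2\ls\ep^2$. Hence $\sum_{i\le j}\|\kappa_{ij}\|_{L^1_t}\ls\ep^2$. By \eqref{crude}, the right side of \eqref{eq} is $O(\ep^22^{-ls}c_l)$ in $L^1L^2$, and Duhamel's formula closes the bootstrap. Then \eqref{equiv} gives $\|du_k\|_{L^2L^{2d}}\ls c_k$, and we sum using Lemma \ref{kernel}.
\end{proof}

\section{Higher Regularity, Existence \& Proofs of the Theorems}\label{exist}

For data in $\mathcal H^{d/2}$ define the envelope
\[
c_l=\sum_k2^{-|k-l|/8-2(l_+-k_+)_+}a_k(0).
\]
Then $\|c\|_{\ell^2}\ls\|u[0]\|_*$. If $u[0]\in\mathcal H^{d/2+\sigma}$ with $0\le\sigma\le2$, then $2^{\sigma l_+}c_l\in\ell^2$.

Energy is conserved, and $\|u-u_\infty\|_2$ grows at most linearly. So the bound $a_l(t)\ls c_l$ controls the $\mathcal H^{d/2+\sigma}$ norm on bounded intervals. For $\sigma=2$ it controls $\|du\|_\infty$. By the classical local theory, a solution continues and keeps all its higher regularity as long as $du\in L^1_tL^\infty_x$. Thus small data in $\mathcal H^\infty$ have global solutions whenever Proposition \ref{apriori} applies uniformly in $I$.

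\begin{proof}[Proof of Theorem \ref{main}]
Approximate the data by
\[
u^{(k)}[0]=\Big(\pi(U_k),\,\pi'(U_k)\sum_{j\le k}P_ju_1\Big)\in\mathcal H^\infty.
\]
As in Proposition \ref{frame}(i), $\tn{du^{(j)}-du^{(j-1)}}_j\ls a_j(0)$ at $t=0$. By Lemma \ref{reg} and \eqref{env}, these data converge to $u[0]$ in $\mathcal H^{d/2}$, and all lie under the envelope $Cc_l$. The global solutions $u^{(k)}$ obey Proposition \ref{apriori}(i) uniformly.

Since $d/2>1$, the Rellich and Arzel\`a--Ascoli theorems give a subsequence converging in $H^1_{\rm loc}\times L^2_{\rm loc}$, locally uniformly in time. The limit solves \eqref{wm} and inherits the envelope bounds. By the equation, each dyadic piece of $u[t]$ is continuous in $L^2\times L^2$. The envelope bound then gives continuity in $\mathcal H^{d/2}$. Higher regularity follows from the discussion above. This proves (i).

For (ii) and (iii), apply Proposition \ref{apriori}(ii) to $u^{(k)}$, on unit intervals and on arbitrary intervals respectively. The linear estimates needed are in Proposition \ref{L2}. Uniqueness was shown in Section \ref{uniq}.
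\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
If (a) holds, repeat the preceding proof using Proposition \ref{apriori}(ii). If (b) holds, take $N=S^1$ and $u=e^{i\ep\phi}$, where $\phi$ is a real free wave with data in $C_c^\infty$. By uniqueness this is the solution in (b). Letting $\ep\to0$ gives (a).
\end{proof}

\section{Linear Dispersive Estimates in the Presence of Trapping}\label{lin}

We now prove Theorem \ref{linear}. Implicit constants may depend on $\nu$. Exponents written $C$ or $c$ do not.

\subsection{Cells and Symbols}
Multiply the space-time metric by $\la^2$. Then $z$ has frequency one and $z'$ has frequency $\la_1=\la'/\la\ge1$. Normalize both to have $L^\infty L^2$ norm at most one, and write $q'=\cE z'$. Put $r=1+\la\ang x$.

Let $P$ be the rescaled $\ti P_l$, so that $Pz=z$. We truncate $\La$ smoothly outside $[\frac1{32},32]$ when it acts on localized pieces of $z$, and similarly at frequency $\la_1$ for $z'$. Let $X$ generate the unit speed geodesic flow. For $\xi\ne0$ let $n(\xi)=(1,-\xi/|\xi|)$, the symbol of $\cE^+$.

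Cover $\{r\ge2\}$ by coordinate balls $B$, called \emph{cells}, whose radius $\varrho=\varrho_B$ is a small fixed multiple of $r$. We arrange that the balls $10B$ overlap boundedly and lie within the convexity radius. After scaling $10B$ to unit size, the metric is uniformly smooth. If $\{r<2\}$ is nonempty, it is one more cell, with $\varrho=1$. On cells with $\varrho\ls1$ we need only Lemma \ref{kernel}. A \emph{box} is a set $\Omega=I'\times B$ with $|I'|\le\varrho_B$.

By finite propagation speed, smooth compactly supported functions of $\La$ act on a cell as semiclassical pseudodifferential operators with parameter $1/\varrho$. Their kernels between a cell and the complement of its double decay faster than any power of $r(x)+r(y)$, by Lemma \ref{kernel}. We call these contributions \emph{tails}. We use the standard calculus \cite[Chapters 4 and 14]{Zw} on each cell.

For $D\ge1$, let $S(D)$ consist of symbols supported in $|\xi|\simeq1$ and $r\ge D^{C_*}$, with
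\[
|(r\p_x)^a\p_\xi^b\mathsf a|\le C_{ab}D^{|a|+|b|}.
\]
The large constant $C_*$ is fixed in Lemma \ref{gram}; no exponent used to choose it depends on it. Functions on $S^*M$ are extended homogeneously and cut off in $|\xi|_g$ outside $[\frac18,8]$. Let $\Op$ be the left quantization, patched over the cells. Remainders in the composition formula and in the sharp G\aa rding inequality gain a factor $D^C/r\le r^{-1/2}$. For $\mathsf a\in S(D)$ and $V=V_l[A]$ we have $\|\Op(\mathsf a)\|_{2\to2}\ls1$ and
\begin{gather}
\|\Op(\mathsf a)\|_{\infty\to\infty}\ls D^C,\qquad\|\Op(\mathsf a)\|_{2\to\infty}\ls\sup_x\|\mathsf a(x,\cdot)\|_{L^2_\xi},\label{opb}\\
\|[V,\Op(\mathsf a)]\|_{2\to2}\ls D^C\big\||\nabla A|+|A|/r\big\|_\infty.\label{Vcomm}
\end{gather}
For \eqref{Vcomm}, commute the components of $A$ by Schur's test, and commute $\cR P$ by the calculus.

\subsection{Local Energy Estimates}
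Let
\[
\cL(R)=R^{-1}\|z\|^2_{L^2(I\times\{R/2\le r\le2R\})},\qquad\cL_*=\sup_R\cL(R).
\]

\begin{lem}\label{comm}
Let $G\in S(D)$ be a real function on $S^*M$, supported in $r\ge R$. Let $\mathsf a_B$ be bounded in $S(D)$ and supported in $3B$. Suppose $rXG\ge\sum_B|\mathsf a_B|^2-\chi^2$, where $\chi(x)$ is smooth at scale $r$. Then
\begin{multline*}
\sum_B\varrho_B^{-1}\|\Op(\mathsf a_B)z\|_{L^2_{t,x}}^2\ls(\log2D)^\nu+\|r^{-1/2}\chi z\|^2_{L^2_{t,x}}\\
+\sum_{2^j\ge R/C}2^{-j/2}\cL(2^j)+R^{-20}\cL_*.
\end{multline*}
\end{lem}

\begin{proof}
Use \eqref{X} with $m\simeq C\log2D$. Since $V$ is skew-adjoint,
\[
\tfrac d{dt}\re\ang{\Op(G)z,z}=\re\ang{(i[\La,\Op(G)]+[\Op(G),V])z,z}+O(\|f^m\|_2).
\]
By \eqref{Vcomm}, the term with $V$ has time integral $O(1)$. The first commutator has principal symbol $XG$. Apply the sharp G\aa rding inequality on each cell and integrate in time. The remainders give the sum over $j$, and the tails give the last term.
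\end{proof}

For bounded frequencies we use the following consequence of \cite[Theorem 1.1]{BR} and of the limiting absorption principle at positive energies recalled there. In the original metric, for every $\tau_0$,
\begin{equation}\label{LAP}
\|\ang x^{-1}v\|_2\le C_{\tau_0}\|\ang x(\Delta_g+\tau^2)v\|_2\qquad(v\in C_c^\infty,\ 0\le\tau\le\tau_0).
\end{equation}

\begin{lem}\label{LED}
We have $\cL_*\ls(\log(2+\la))^{\nu+2\gamma}$. In particular $\|r^{-3/4}z\|_{L^2_{t,x}}\ls1$.
\end{lem}

\begin{proof}
Let $R=K(1+\la)$, with $K$ a large constant. Use \eqref{X} with $2^{-m}\simeq R^{-10}$, and split $I$ into $O(m^\nu)$ intervals on which $\|f^m\|_{L^1L^2}\le1$. Extend $z$ from one such interval by free waves, and cut it off in time. It suffices to prove $\cL_*\ls(\log(2+\la))^{2\gamma}$ for the resulting function on $\R$.

Near infinity, in the original metric, let $\mathsf v=X|x|$. Then
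\begin{equation}\label{radial}
|x|X\mathsf v=1-\mathsf v^2+O(|x|^{-\rho}).
\end{equation}
So $\log|x|+\mathsf v$ increases at rate $\simeq1/|x|$ where $\mathsf v\ge-\frac12$. Take
\[
G=F_1(\log(\la|x|/R')+\mathsf v)F_2(\mathsf v).
\]
Here $F_1,F_2$ are nondecreasing, $F_1$ vanishes on $(-\infty,-4]$, $F_1'=1$ on $[-3,3]$, and $F_1$ is constant on $[4,\infty)$. The function $F_2$ passes from $0$ to $1$ on $[-\frac12,-\frac14]$. Apply Lemma \ref{comm}, with $D=1$, to $G(x,\xi)-G(x,-\xi)$. For $R'\gg1+\la$ we get
\[
\cL(R')\ls1+(R')^{-1/2}\sup_{R''\ge R'/C}\cL(R'')+(R')^{-20}\cL_*.
\]
Twenty iterations give $\cL(R')\ls\Theta^2:=1+R^{-10}\cL_*$ for $R'\ge R/8$, if $K$ is large.

Let $\chi$ equal one on $[0,1]$ and vanish on $[2,\infty)$. Put $w=P\chi(r/R)z$. Then $(\p_t+i\La)w=f_1+f_2$, where $\|f_1\|_{L^1L^2}\ls1$ and
\[
R\|f_2\|_{L^2_{t,x}}+\|w\|_{L^2_{t,x}(r\ge R)}+\|w-\chi(r/R)z\|_{L^2_{t,x}}\ls R^{1/2}\Theta.
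\]
The term $f_2$ contains the commutator with $\chi$ and the potential, which has size $R^{-10}$. Subtract from $w$ the function $\int_0^R(1-\sigma/R)e^{-i\sigma\La}f_1(t-\sigma)\,d\sigma$. This removes $f_1$ and preserves the displayed bounds.

Take the Fourier transform in time, so that $(\La-\tau)\hat w=-i\hat f_2$. Unless $\tau\simeq1$, we have $\|\hat w\|_2\ls\|\hat f_2\|_2$. For $\tau\simeq1$ and $v$ supported in $r\le16R$, we have
\[
\|v\|_2\ls\mathsf C(1+\la)\|(\La^2-\tau^2)v\|_2.
\]
Here $\mathsf C=C_K(\log\la)^\gamma$ for large $\la$, by (H2), and $\mathsf C=C_{\la_0}K^2$ for $\la\le\la_0$, by \eqref{LAP}. Apply this to $v=\chi(r/8R)\hat w$, and bound the commutator by Caccioppoli's inequality. Plancherel's theorem gives $\|w\|_{L^2_{t,x}}\ls\mathsf CR^{1/2}\Theta$. Hence
\[
\cL_*\ls K\mathsf C^2(1+R^{-10}\cL_*).
\]
For fixed $K$, the last term is absorbed once $\la\ge\la_0$. For $\la\le\la_0$ it is absorbed by taking $K$ larger. The second assertion follows since $r\ge1+\la$.
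\end{proof}

\subsection{Removing a Thin Set of Directions}
The next lemma replaces the loss in $\la$ by a loss in a free parameter. Let $\vartheta_B$ be a cutoff equal to one on $2B$ and supported in $3B$.

\begin{lem}\label{thin}
For $D\ge2$ there is $\mathsf b_D\in S(D)$, with $0\le\mathsf b_D\le1$, whose support meets each unit cotangent sphere in measure $O(D^{-c})$, and which has the following property. Put $\sB_D=\Op(\mathsf b_D)$ and $z_B=\vartheta_B(1-\sB_D)z$. Let $m\ge C\log D$ and $V=V_l[A^m]$. Then each $I\times B$ can be partitioned into boxes $\Omega=I'\times B$ so that
\begin{gather*}
\sum_\Omega\|z_B\|_\Omega^2\ls m^{\nu'-1},\qquad\text{where}\\
\|z_B\|_\Omega=\|z_B\|_{L^\infty(I';L^2)}+\|(\p_t+i\La-V)z_B\|_{L^1(I';L^2)}.
\end{gather*}
The sum is over all boxes of all cells.
\end{lem}

\begin{proof}
We construct the symbol in the original metric. Let $\ti X=\ang xX$. This vector field has bounded derivatives in the cells scaled to unit size. For large $R_1$, the function $\frac12X\ang x^2-\frac12\ang x-R_1$ has $X$-derivative at least $\frac14$ wherever it is nonnegative. So each orbit crosses its zero set at most once, and does so transversally.

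Let $\tau_+\in(-\infty,\infty]$ be the $\ti X$-time of this crossing, and put $\tau_-(x,\xi)=\tau_+(x,-\xi)$. Where they are finite, $\ti X\tau_\pm=\mp1$. By Gronwall's inequality and the implicit function theorem, the derivatives of $\tau_\pm$ of order $j$ are $O_j(e^{CjT})$ where $|\tau_\pm|\le4T$. Take $T=c\log D$, and let $\chi$ vanish on $[0,1]$ and equal one on $[2,\infty)$. Then
\[
\mathsf b_D=\chi(r/D^{C_*})\,\chi(|\tau_+|/T)\,\chi(|\tau_-|/T)\in S(D).
\]

Consider a point of the support. If $\tau_+\le-T$, the orbit has had $\mathsf v\ge\frac12$ for an $\ti X$-time $T$. By \eqref{radial}, $|x|\ge e^{cT}$ and the direction is within $Ce^{-cT}$ of the radial one. The case $\tau_-\le-T$ is symmetric. Otherwise $\tau_\pm\ge T$. By \eqref{radial}, $\min(\tau_+,\tau_-)\le C$ outside a fixed compact set $K$. So the geodesic stays in $K$ for $|t|\le T-C$, and (H1) applies. This proves the bound on the support.

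Let $\mathsf a_B$ be bounded in $S(D)$, and supported in $3B$ where $r\ge2D^{C_*}$ and $\min|\tau_\pm|\le2T$. Apply Lemma \ref{comm} to the symbols $cT^{-1/2}\mathsf a_B$ and
\[
G=\chi(r/D^{C_*})\big(F(\tau_-/T)-F(\tau_+/T)\big),
\]
where $F'\ge0$ equals one on $[-2,2]$ and is supported in $[-3,3]$. The negative part of $XG$ lies in $r\simeq D^{C_*}$. The region $r\ls D^{C_*}$ is empty unless $\la\ls D^{C_*}$, and in that case $\cL_*\ls(\log D)^{\nu+2\gamma}$. Using Lemma \ref{LED} for the remainders as well, we obtain
\begin{equation}\label{micro}
\sum_B\varrho_B^{-1}\|\Op(\mathsf a_B)z\|^2_{L^2_{t,x}}+\|r^{-1/2}z\|^2_{L^2_{t,x}(r\ls D^{C_*})}\ls(\log D)^{\nu'-1}.
\end{equation}
Away from $r\ls D^{C_*}$, both $\vartheta_B(1-\mathsf b_D)$ and $\varrho_BX(\vartheta_B(1-\mathsf b_D))$ are admissible choices of $\mathsf a_B$.

Split $I$ into $O(m^\nu)$ intervals on which $\|f^m\|_{L^1L^2}\le1$. For each $B$, divide each of them into intervals of length $\varrho_B$ and a shorter last interval. We have
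\[
(\p_t+i\La-V)z_B=\vartheta_B(1-\sB_D)f^m+[i\La-V,\vartheta_B(1-\sB_D)]z.
\]
By Minkowski's inequality and \eqref{Vcomm}, the terms with $f^m$ and $V$ contribute $O(m^\nu)$ to the square sum. The term with $\La$ is bounded by Cauchy--Schwarz in time, \eqref{micro} and Lemma \ref{LED}.

It remains to bound $\|z_B\|_2$ at one time in each box. On intervals of full length, average and use \eqref{micro}. On the last intervals, use the right endpoint. It is common to all $B$, so these contribute $O(m^\nu)$.
\end{proof}

\subsection{Reduction to Free Waves in a Box}
Put $\sS_1=\cE^+P$, and $\sS_D=\cE^+P\sB_DP$ for $D\ge2$. For $\zeta=(t,x)$ and $\zeta'=(t',x')$, let $K_D(\zeta,\zeta')$ be the kernel of $\sS_De^{-i(t-t')\La}\sS_D^*$.

\begin{lem}\label{transfer}
Let $\mu=\mu_t\,dt$ be a measure on $I\times M$ of mass at most $L$, where $L\ge\max(2,D)$. Let $\Xi(\zeta)$ be a bounded family of linear maps on covectors. Let $\mathsf G_\Omega$ be the operator on $L^2(\Omega,\mu)$ with kernel $\Xi(\zeta)K_D(\zeta,\zeta')\Xi(\zeta')^*$. Then
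\[
\int|\Xi\sS_Dz|^2d\mu\ls(\log L)^{\nu'-1}\Big(\sup_\Omega\|\mathsf G_\Omega\|+L^{-1}\Big)+D^{-2}\sup_t\int r^{-2d}d\mu_t.
\]
\end{lem}

\begin{proof}
Let $A$ be $\delta$-slow, and let $U(t,t')$ be the unitary propagator of $-i\La+V$. We claim that on any box the kernel $K_D^V$ of $\sS_DU(t,t')\sS_D^*$ satisfies
\begin{equation}\label{close}
|K_D^V-K_D|\ls D^C\delta^c.
\end{equation}
Put $R=|t-t'|$. If $R\le\delta^{-1/2}$, this follows from Duhamel's formula and Bernstein's inequality. If $R>\delta^{-1/2}$, we show that both kernels are small.

Let $\theta=\delta^{c'}$ with $c'$ small. Let $\mathsf a_0$ be a cutoff to $\dist(\cdot,x')\le\theta R$ and $|\xi|\simeq1$. Let $\mathsf a_\sigma$ be its transport by the geodesic flow, for $|\sigma|\le R$. Since $R\le\varrho$,
\[
|\p_x^a\p_\xi^b\mathsf a_\sigma|\ls(\theta R)^{-|a|}\theta^{-|b|}.
\]
The calculus with parameter $1/R$ gives
\[
\|\p_\sigma\Op(\mathsf a_\sigma)+[i\La-V,\Op(\mathsf a_\sigma)]\|\ls\theta^{-C}\big(R^{-2}+\delta R^{-1}+\||\nabla A|+|A|/r\|_\infty\big).
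\]
Hence $U\Op(\mathsf a_0)=\Op(\mathsf a_{t-t'})U+O(\theta^{-C}\delta^{1/2})$ on $L^2$.

The kernel of $\sS_D^*$ with second argument $x'$ is bounded in $L^2$. The operator $\Op(\mathsf a_0)$ fixes it up to $O(D^C\theta^{-C}/R)$. The exponential map is bi-Lipschitz on the cell, so at each point $\mathsf a_{t-t'}$ is supported in a cap of directions of radius $O(\theta)$. By \eqref{opb}, $|K_D^V|\ls D^C(\theta+\theta^{-C}\delta^{1/2})$. The same holds for $V=0$, and \eqref{close} follows.

Now apply Lemma \ref{thin} with parameters $D_1=L^C$ and $m\simeq C'\log L$, where $C'\gg C\gg1$. By \eqref{opb}, $|\sS_D\sB_{D_1}z|\ls L^{-1}$. On $B$, the function $\sS_D(1-\sB_{D_1})z$ equals $\sS_Dz_B$ up to a tail of size $O(D^{-1}r^{-d}\|r^{-1}z(t)\|_2)$. The factor $D^{-1}$ comes from the support of $\mathsf b_D$. By Lemma \ref{LED}, the tails give the last term of the estimate.

Finally, Duhamel's formula for $U$, Minkowski's inequality and $TT^*$ give
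\[
\int_\Omega|\Xi\sS_Dz_B|^2d\mu\ls\big(\|\mathsf G_\Omega\|+L\sup|K_D^V-K_D|\big)\|z_B\|_\Omega^2.
\]
By \eqref{close}, the second term in parentheses is $O(L^{-1})$. Sum over $\Omega$.
\end{proof}

We recall the form of the free kernel on a box. Put $R=|t-t'|$ and $\mathsf d=\dist(x,x')$. Let $n_{\zeta\zeta'}=dt-\operatorname{sgn}(t-t')\,d_x\mathsf d$. The Hadamard parametrix and stationary phase in the angular variables \cite{Sog} give
\begin{equation}\label{had}
K_D=k\,n_{\zeta\zeta'}\otimes n_{\zeta'\zeta}+k',\qquad|k|+\ang R|k'|\ls D^C\ang R^{-\frac{d-1}2}\ang{R-\mathsf d}^{-2},
\end{equation}
with $k$ scalar. Here $\ang R=(1+R^2)^{1/2}$. The leading term arises by evaluating the symbols of $\sS_D$ and $\sS_D^*$ on the ray from $\zeta'$ to $\zeta$. Only finitely many derivatives of $\mathsf b_D$ enter, which accounts for $D^C$.

\begin{proof}[Proof of \eqref{S}]
Choose $x(t)$ measurably so that $|\cE^+z(t,x(t))|\ge\frac12\|\cE^+z(t)\|_\infty$. For $t\in E$ let $\mu_t$ be the unit mass at $x(t)$. By \eqref{had}, $|K_1|\ls\ang{t-t'}^{-1}$, so $\|\mathsf G_\Omega\|\ls\log L$. Apply Lemma \ref{transfer} with $D=1$.
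\end{proof}

\subsection{Null Form Estimates}

\begin{lem}\label{flux}
Let $\phi$ be a $1$-Lipschitz function on $M$, and let $I'\subset I$ be an interval of length at most $R$, where $R\ge2$. Then
\[
\int_{I'}\int_M\ang{t-\phi}^{-2}|Q(dt-d\phi,q')|^2\,dx\,dt\ls(\log R)^\nu.
\]
\end{lem}

\begin{proof}
Use \eqref{X} for $z'$ with $2^{-m}\simeq1/R$, and let $W=\arctan(t-\phi)$. Then
\[
\frac d{dt}\int W|q'|^2=\int\ang{t-\phi}^{-2}\big(|q'|^2+2q_0'\,q_x'\cdot\nabla\phi\big)+2\re\ang{JW\cE z',Vz'+f^m}.
\]
The expression in parentheses is $|q'_x+q'_0\nabla\phi|^2+(1-|\nabla\phi|^2)|q'_0|^2$. It dominates a multiple of $|Q(dt-d\phi,q')|^2$.

By Lemma \ref{kernel}, $JW\cE z'=Wz'+O(\la_1^{-1})$ in $L^2$. Also $\|V\|\ls\la_1/R$ and $\|[W,V]\|\ls1/R$. As $V$ is skew-adjoint, its contribution is $O(1/R)$. Integrate over $I'$.
\end{proof}

For $Z\subset I\times M$ we now take
\[
\mu=1_Z|q'|^2dx\,dt,\qquad\Xi=Q(\,\cdot\,,q'/|q'|).
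\]
Then $\mu_t(M)\le1$ and $\int|\Xi\sS_Dz|^2d\mu=\int_Z|Q(\sS_Dz,q')|^2$.

\begin{lem}\label{gram}
If $D=1$, then $\|\mathsf G_\Omega\|\ls R^{d+1}\sup_Z|q'|^2+R^{-1/2}$ for every $R\ge2$. If $D\ge2$ and $C_*$ is large enough, then $\|\mathsf G_\Omega\|\ls D^{-c}$.
\end{lem}

\begin{proof}
We use Schur's test in the following form. If a kernel is bounded by $w(\zeta,\zeta')h(\zeta,\zeta')h(\zeta',\zeta)$ with $w$ symmetric, then its norm is at most $\sup_{\zeta'}\int w\,h(\zeta,\zeta')^2d\mu(\zeta)$.

Consider the region $|t-t'|\simeq R'\ge R$. Apply the test to the first term of \eqref{had}, with $h=|\Xi n_{\zeta\zeta'}|$. Lemma \ref{flux}, with $\phi=t'\pm\dist(\cdot,x')$, gives the bound $D^C(R')^{-1}(\log R')^\nu$. The term $k'$ gives $D^C/R'$, since $\mu_t(M)\le1$. The region $|t-t'|\le R$, $\mathsf d\ge2R$ gives $D^C/R$ for the same reason. Together these contribute $O(D^CR^{-1/2})$.

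There remains the region $|t-t'|\le R$, $\mathsf d\le2R$. The kernel is bounded, which proves the first assertion.

For the second, choose $R=D^{C_3}$ with $D^CR^{-1/2}\le D^{-1}$. On cells with $\varrho\ll D^{C_*}$, the kernel $K_D$ consists of tails and is $O(D^{-C_*})$. Cover the other boxes by boundedly overlapping cubes of side $10R$. On each cube use normal coordinates at its center $x_0$, and freeze the coefficients. Up to $O((DR)^CD^{-C_*})$, $K_D$ becomes the flat kernel. In polar coordinates in frequency, this is
\[
\int_{S^{d-1}}\mathsf b_D(x_0,\omega)^2\,k_0(t-t'-(x-x')\cdot\omega)\,n(\omega)\otimes n(\omega)\,d\omega,
\]
with $k_0$ Schwartz. For each $\omega$, use Schur's test and Lemma \ref{flux}, where $\phi$ is a $1$-Lipschitz extension of $(1-CR/\varrho)\,x\cdot\omega$ plus a constant. Integration over the support of $\mathsf b_D(x_0,\cdot)$ gives the bound
\[
D^{-c}(\log R)^\nu+(DR)^CD^{-C_*}.
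\]
Now fix $C_*$ large.
\end{proof}

\begin{proof}[Proof of \eqref{B}]
Write $\mathsf Q=Q(\cE z,q')$. By \eqref{Sp} and Bernstein's inequality, the norms $\|q'\|_{L^6_{t,x}}$, $\|\mathsf Q\|_{L^\infty_{t,x}}$, $\|\mathsf Q\|_{L^\infty L^2}$ and $\|\mathsf Q\|_{L^{3/2}L^\infty}$ are all $O(\la_1^C)$.

Suppose $|\mathsf Q|>h$ on a set of measure $L\gg\la_1^C$. By the $L^6$ bound, $|q'|\le L^{-1/7}$ on a subset $Z$ of measure $L/2$. Lemmas \ref{transfer} and \ref{gram}, with $D=1$ and $R$ a small power of $L$, give $h^2L\ls L^{-c}$. Hence $\|\mathsf Q\|_{L^p_{t,x}}\ls\la_1^C$ for some fixed $p<2$.

Interpolation with the $L^{3/2}L^\infty$ bound gives \eqref{B} for some $p_0<2$. Using the $L^\infty L^2$ bound, we may increase $p_0$ so that $p_0\ge\frac95$.
\end{proof}

The last lemma treats transversal interactions with no dependence on $L$.

\begin{lem}\label{glimm}
Let $\theta$ be small and $\la_1\ge\theta^{-C}$. In Lemma \ref{thin} take $2^{-m}\le\theta^2$. On each box $\Omega=I'\times B$ we have
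\[
\|Q(\cE Pz_B,q')\|^2_{L^2(B)}\ls\theta^2\|Pz_B\|_\infty^2\|z'\|^2_{L^2(2B)}+h_\Omega(t),
\]
where $\int_{I'}h_\Omega\,dt\ls\theta^{-C}\|z_B\|_\Omega^2$.
\end{lem}

\begin{proof}
Normalize $\|z_B\|_\Omega=1$. If $\varrho\le\theta^{-C}$, Bernstein's inequality suffices. Otherwise cover $B$ by $O(\theta^{-C})$ boundedly overlapping balls of radius $\theta^2\varrho$. On one of them choose linear coordinates in which $g_{ij}=\delta_{ij}+O(\theta^2)$. With a cutoff $\chi$ equal to one on its double, put $v=\chi Pz_B$ and $v'=\chi z'$.

Write $\op$ for flat Fourier multipliers, cut off to frequencies $\simeq1$ for $v$ and $\simeq\la_1$ for $v'$. On the ball we may replace $Q$ by the flat null form, $\cE^+Pz_B$ by $\op(n)v$, and $\cE^+z'$ by $\op(n)v'$. The errors are $O(\theta^2\|v\|_\infty\|v'\|_2)$ in $L^2$, together with tails, which go into $h_\Omega$.

\emph{Reduction to separated directions.} Take a partition $\sum_\omega\chi_\omega^2=1$ into sectors of angle $\theta$. Put $v_\omega=\op(\chi_\omega)v$ and $v'_\omega=\op(\chi_\omega)v'$. The function $\mathsf q=\re\op(n)v$ has frequency $O(1)$. It therefore commutes with the cutoffs at frequency $\la_1$ up to $O(\theta^{-C}\la_1^{-1}\|v\|_\infty)$. By Plancherel's theorem,
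\[
\|Q(\mathsf q,\op(n)v')\|_2^2\ls\sum_{\omega'}\int|Q(\mathsf q,n(\omega'))|^2|v'_{\omega'}|^2dx+\theta^2\|v\|_\infty^2\|v'\|_2^2.
\]
The symbol $Q(n(\xi),n(\omega'))$ vanishes at $\xi/|\xi|=\omega'$. For a fixed large $K$, its part in the sectors with $|\omega-\omega'|\le K\theta$ therefore has kernel of $L^1$ norm $O(\theta)$. So it suffices to prove
\begin{equation}\label{trans}
\int_{I'}\int|\op(\mathsf p)v_\omega|^2|v'_{\omega'}|^2dx\,dt\ls\theta^{-C}\qquad\text{if }|\omega-\omega'|>K\theta,
\end{equation}
where $\mathsf p=\chi_\omega Q(n(\cdot),n(\omega'))$.

\emph{Transport equations.} Commuting the cutoffs through the equation gives
\[
(\p_t+\omega\cdot\p_x)v_\omega=\mathcal Kv_\omega+F,\qquad\|F\|_{L^1(I';L^2)}\ls\theta^{-C}.
\]
Here $\mathcal K$ is the skew-adjoint part of the operator with symbol
\[
-i(|\xi|_g-\omega\cdot\xi)-A_0-g(A_x,\xi)/|\xi|_g,
\]
cut off to a neighborhood of the supports of $\chi$ and $\chi_\omega$. Indeed, all commutators and symmetrization errors have norm $O(\theta^{-C}(\varrho^{-1}+\||\nabla A|+|A|/r\|_\infty))$.

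This symbol is $\theta^2$ times a bump function adapted to the sector. So the kernel of $\mathcal K$ is bounded by $\theta^2$ times an $L^1$-normalized rapidly decaying function of $x-y$, with dimensions $1\times\theta^{-1}\times\dots\times\theta^{-1}$.

The same holds for $v'_{\omega'}$, using \eqref{X} with $2^{-m}\simeq\theta^2$. Its kernel has $L^1$ norm larger by $\la_1$ and dimensions smaller by $\la_1$. In both cases the first moment of the kernel is $O(\theta)$.

\emph{The interaction functional.} Let $\mathbf e=(\omega-\omega')/|\omega-\omega'|$ and $W(\sigma)=\arctan(\theta\sigma)$. Set
\[
\mathsf M(t,\sigma)=\int W(x\cdot\mathbf e-\sigma)|v_\omega|^2dx,\qquad\mathsf m=-\p_\sigma\mathsf M\ge0.
\]
Define $\mathsf M',\mathsf m'$ in the same way from $v'_{\omega'}$. The derivative of $W$ varies slowly at scale $\theta^{-1}$. Hence Schur's test gives $|\ang{[W,\mathcal K]v_\omega,v_\omega}|\le C\theta\mathsf m$, with $C$ independent of $K$. Therefore
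\[
\p_t\mathsf M=(\omega\cdot\mathbf e+O(\theta))\mathsf m+O(\|F\|_2),
\]
and similarly for $\mathsf M'$. Integrating by parts in $\sigma$, we find
\[
\frac d{dt}\int\mathsf M\mathsf m'\,d\sigma\ge(K-C)\theta\int\mathsf m\mathsf m'\,d\sigma-C(\|F\|_2+\|F'\|_2).
\]
The functional on the left is bounded. For $K$ large we conclude that $\iint\mathsf m\mathsf m'\,d\sigma\,dt\ls\theta^{-C}$. By Cauchy--Schwarz, $|\op(\mathsf p)v_\omega(x)|^2\ls\theta^{-C}\mathsf m(\sigma)$ whenever $|\sigma-x\cdot\mathbf e|\le\theta^{-1}$. This gives \eqref{trans}.
\end{proof}

\begin{proof}[Proof of \eqref{G}]
We show that for all large $D\le L$,
\begin{equation}\label{opt}
\|Q(\cE z,q')\|^2_{L^2(E;L^2)}\ls D^C+D^{-c}(\log L)^{\nu'}.
\end{equation}
Take $\theta=D^{-C_4}$ with $\theta\|1-\sB_D\|_{\infty\to\infty}\le D^{-1}$. If $\la_1\le\theta^{-C}$, then \eqref{opt} follows from \eqref{B} and the $L^\infty L^2$ bound. Otherwise write
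\[
\cE^+z=\sS_Dz+\cE^+P(1-\sB_D)z.
\]
By Lemmas \ref{transfer} and \ref{gram} with $Z=E\times M$, the first term contributes $O(D^{-c}(\log L)^{\nu'})$.

On a cell, the second term equals $\cE^+Pz_B$ up to tails, which are bounded in $L^2L^\infty$ by Lemma \ref{LED}. Lemmas \ref{thin} and \ref{glimm}, with $m\simeq\log D$, bound its contribution by a multiple of $D^C+D^{-2}\|z\|^2_{L^2(E;L^\infty)}$. Together with \eqref{S}, this proves \eqref{opt}.

We may assume that $L$ is large in terms of $\nu$. The choice $D=(\log L)^{\nu'/(C+c)}$ gives \eqref{G} with $\alpha=C/(C+c)$. This exponent does not depend on $\nu$.
\end{proof}

\subsection{Estimates that are $L^2$ in Time}

\begin{prop}\label{L2}
Let $d\ge4$. Free waves satisfy $\|d\phi\|_{L^2(I;L^{2d})}\ls\|\phi[0]\|_*$ if $|I|\le1$. Under {\rm(H1$'$)} and {\rm(H2)} this holds for $I=\R$.
\end{prop}

\begin{proof}
By Lemma \ref{kernel} it suffices to treat one frequency, so let $z$ be a free wave normalized as above. Since $d\ge4$, there is $p<2d$ with $(d-1)(\frac12-\frac1p)>1$. By \eqref{had}, interpolation and Young's inequality, the $L^2L^p$ estimate holds at frequency one on each box.

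For $|I|\le1$ in the original metric and $\la\ge1$, sum this over cells, using the energy bound and Bernstein's inequality. For $\la\le1$, Bernstein's inequality suffices.

For the global estimate, fix a large $j_0$ and write
\[
z=(1-\sB_{2^{j_0}})z+\sum_{j\ge j_0}z^j,\qquad z^j=(\sB_{2^j}-\sB_{2^{j+1}})z.
\]
Lemma \ref{thin}, with $A^m=0$ and $f^m=0$, bounds the first term. It also gives $\sum_B\|\vartheta_Bz^j\|^2_{L^2L^p}\ls j^C$.

We use (H1$'$) and the description of the support of $\mathsf b_D$ in that lemma. In suitable coordinates on $3B$, the function $\vartheta_Bz^j$ has frequencies in the slab $|\xi_1|\ls2^{-cj}$, $|\xi|\ls1$. In the compact region we take $\p_1=Y$, after making the cells small enough. Near infinity we take an angular coordinate. The errors are $O(\varrho_B^{-10d}\|r^{-1}z\|_2)$, and occur only for $\varrho_B\gtrsim2^j$. Bernstein's inequality on the slab gains $2^{-cj}$ in passing from $L^p$ to $L^{2d}$. So the series converges in $L^2L^{2d}$.
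\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{kernel}}\label{kernelproof}
The manifold $M$ satisfies the Euclidean Sobolev inequality, and balls of radius $R$ have volume $\simeq R^d$. So its heat kernel has Gaussian upper bounds, and its Green function is $O(\dist^{2-d})$. The case $a=b=0$ is a standard consequence of this and finite propagation speed. It applies also to $\Delta_x^j\Delta_y^{j'}K$. We claim that for all $R>0$,
\begin{equation}\label{grad}
|\nabla f(x)|\ls R^{-1}\sup_{B(x,R)}|f|+R\sup_{B(x,R)}|\Delta_gf|.
\end{equation}
With $R=2^{-k}$ this bounds the first derivatives in each variable. Higher derivatives follow from interior estimates for $f-f(x)$ on balls of radius $c\ell_k(x)$.

For $R\ls\ang x$, \eqref{grad} is an interior estimate. Put $M_\ell=\{\ang x\le\ell\}$. It remains to show that if $|f|\le R$ and $|\Delta_gf|\le1/R$ on $M_R$, then $f$ has oscillation $O(\ell)$ on $M_\ell$ for $1\le\ell\le R$. We use Campanato's iteration. We may assume $\rho<1$. Extend the coordinates $x^j$ smoothly to $M$, and let
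\[
\Theta(\ell)=\ell^{-1}\min_{a,p}\sup_{M_\ell}|f-a-p\cdot x|,
\]
with minimizer $(a_\ell,p_\ell)$.

Consider uniformly bounded harmonic functions on $M_\ell$, with $\ell\to\infty$. After rescaling, a subsequence converges to a Euclidean harmonic function on the punctured ball. The singularity is removable, and by the maximum principle the convergence is uniform on $M_{\ell/2}$. Hence there is $\theta\in(0,\frac12)$ with the following property for $\ell\ge\ell_0$: every harmonic $h$ on $M_\ell$ is within $\frac\theta2\sup|h|$ of an affine function on $M_{\theta\ell}$.

Since $\Delta_gx^j=O(\ang x^{-1-\rho})$, the Green function bound shows that $f-a_\ell-p_\ell\cdot x$ is within $C(\ell^{1-\rho}|p_\ell|+\ell^2/R)$ of a harmonic function on $M_\ell$. Therefore
\[
\Theta(\theta\ell)\le\tfrac12\Theta(\ell)+C(\ell^{-\rho}|p_\ell|+\ell/R),\qquad|p_{\theta\ell}-p_\ell|\le C\Theta(\ell).
\]
Sum over $\ell=\theta^jR\ge\ell_0$, with $\ell_0$ large. This gives $|p_\ell|+\Theta(\ell)\ls1$, and \eqref{grad} follows.

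In particular, the gradient of the heat kernel is $O(t^{-(d+1)/2})$. Together with volume doubling and the heat kernel bound, this implies that $\cR$ is bounded on $L^p$ for $1<p<\infty$ \cite{ACDH}. Gaussian bounds also give the Littlewood--Paley inequality for $\La$. These two facts prove the last assertion. \qed

\subsection{Examples}\label{examples}
Let $\mathcal T\subset T^*M\setminus0$ be the trapped set, that is, the union of the bounded orbits. If $\mathcal T$ is empty, then so is the set in (H1) for large $T$. In this case (H2) with $\gamma=0$ is the nontrapping resolvent estimate \cite{CV}.

\emph{Normally hyperbolic trapping.} This means that $\mathcal T$ is a smooth symplectic submanifold, and that $T\mathcal T$ has a continuous invariant complement $E^+\oplus E^-$, whose summands are contracted exponentially in the past and in the future respectively.

Embed a large set $M_R\supset K$ in a compact manifold. Let $W\ge0$ be an absorbing potential vanishing exactly on $M_R$. Nonnenmacher and Zworski \cite[Theorem 2]{NZ2} prove that for small $h$,
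\[
\|(-h^2\Delta_g-1-iW)^{-1}\|_{L^2\to L^2}\ls h^{-1}\log(1/h).
\]
Since $Wv=0$, this gives (H2) with $\gamma=1$.

To check (H1), let $\mathsf d(t)$ be the distance to $\mathcal T$ along an orbit that stays over $K$ for $|t|\le T$. By compactness, $\mathsf d(t)$ is small for $|t|\le T-C$. For a fixed large $t_0$, linearization in the normal directions then gives $\mathsf d(t+t_0)+\mathsf d(t-t_0)\ge4\mathsf d(t)$. Hence $\mathsf d(0)\ls e^{-cT}$.

A cotangent fiber is Lagrangian, so its tangent space cannot lie in the proper symplectic subspace $T\mathcal T$. Since $\mathcal T$ is conic, near each of its points some defining function has nonzero derivative along $S_x^*M$. This gives (H1).

If $\mathcal T$ is tangent to a hypersurface of $M$, we obtain (H1$'$) with $Y$ a normal field. An explicit example is $\R\times S^{d-1}$ with the metric $dy^2+(1+y^2)d\omega^2$, divided by $(y,\omega)\mapsto(-y,-\omega)$. Its trapped geodesics are those contained in the photon sphere $y=0$.

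\emph{Hyperbolic trapping.} Suppose the flow on $\mathcal T\cap S^*M$ is hyperbolic, and that $-\frac12\log J^u$ has negative topological pressure, where $J^u$ is the unstable Jacobian. Make the metric Euclidean far out, which does not change $\mathcal T$. The cutoff resolvent is then $O(\tau^{-1}\log\tau)$ by \cite{NZ1}, so (H2) holds.

Suppose also that $\mathcal T\cap S^*M$ has upper box dimension less than $d$. By shadowing, the vectors in (H1) lie within $\delta=Ce^{-cT}$ of $\mathcal T$. If $j$ of them are $\delta$-separated, a short flow produces $\gtrsim j/\delta$ points that are $c\delta$-separated and within $C\delta$ of $\mathcal T$. So $j\ls\delta^{1-d+c}$, and (H1) follows.

\subsection{Proof of Proposition \ref{counter}}
We use quasimodes at a stable closed geodesic, in the spirit of \cite{Ral}. Let $y=((x_1^2+x_2^2)^{1/2}-1,x_3,x_4)$. Choose $\psi\ge0$ smooth and supported in the unit ball of $\R^3$, with $\psi(0)=3$. For small $\eta$ put
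\[
g=(1+\eta\psi(y/\eta))^2dx^2.
\]
The three norms in the statement are $O(\eta)$, $O(\eta^{3/4})$ and $O(\eta^{1/2})$.

The rotation field in the $(x_1,x_2)$ plane has length $f=(1+y_1)(1+\eta\psi(y/\eta))$. We have $f(0)=1+3\eta$, while $f\le1+2\eta$ for $\eta\le|y|\le2\eta$. On angular mode $k$, $-\Delta_g$ is a fixed elliptic operator in $y$ plus the potential $k^2f^{-2}$. Its lowest Dirichlet eigenvalue on $|y|<2\eta$ satisfies $\tau_k^2\le k^2((1+3\eta)^{-2}+o(1))$. By Agmon's estimate, the eigenfunction is exponentially small for $|y|\ge3\eta/2$.

Cutting it off gives real functions $v_k$, supported in a fixed compact set, with $\|v_k\|_2=1$ and $\|(\Delta_g+\tau_k^2)v_k\|_2\ls e^{-ck}$. Their Sobolev norms grow polynomially in $k$. The free wave $\phi_k$ with data $(v_k,0)$ stays within $O(te^{-ck})$ of $\cos(\tau_kt)v_k$ in the energy norm. Hence $\|d\phi_k\|_{L^2L^8}\gtrsim e^{ck/4}$. Take $u^k=\exp(ik^{-C}\phi_k)$ with $C$ large. \qed

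\end{document}
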